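\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Ass}[Def]{Assumption}
\theoremstyle{definition}
\newtheorem{Rem}[Def]{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{On pathwise uniqueness and the Euler--Maruyama approximation for multidimensional stochastic differential equations with rough noise coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a diagonal noise coefficient which oscillates at every point and every scale carries the one-dimensional theory of Yamada, Watanabe and Zvonkin over to all dimensions. There is an explicit $1/2$-H\"older function $h$ such that adding $\eps h(X^i)dB$ to each coordinate, with a single scalar Brownian motion $B$, gives strong existence and pathwise uniqueness for all bounded H\"older drifts and all bounded diffusion matrices of H\"older order above $1/2$. These coefficients may be random and degenerate. In dimension $d\ge2$ no noise coefficient achieves this at order $1/2$. With $d$ Brownian motions we obtain strong solutions for all distributional drifts of regularity above $-1/2$, which is false for additive noise. We also prove that the Euler--Maruyama approximation converges at the rates known in dimension one.
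\end{abstract}

\section{Introduction}

This paper concerns the $d$-dimensional stochastic differential equation (SDE)
\begin{equation}\label{SDE}
X_t=x_0+\int_0^t b(s,X_s)ds+\int_0^t\Sigma(s,X_s)dW_s,\qquad \Sigma=G+\sigma,\quad t\in[0,T].
\end{equation}
Here $W$ is an $m$-dimensional Brownian motion with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions, and $x_0$ is $\mathcal F_0$-measurable. The $d\times m$ matrix $G$ is \emph{diagonal}, by which we mean that its $i$-th row is a function $g_i(x_i)$ of the $i$-th coordinate alone. The matrix $\sigma$ has no such structure. With $\eta_n(s)=\lfloor ns/T\rfloor T/n$, the Euler--Maruyama scheme is
\[
X^{(n)}_t=x_0+\int_0^t b(s,X^{(n)}_{\eta_n(s)})ds+\int_0^t\Sigma(s,X^{(n)}_{\eta_n(s)})dW_s .
\]

For $d=1$, Yamada and Watanabe \cite{YW} proved pathwise uniqueness when $\Sigma$ is $(\frac12+\alpha)$-H\"older, $\alpha\ge0$, and $b$ is Lipschitz. Under ellipticity, Zvonkin \cite{Zv} allowed bounded measurable drifts, and Bass and Chen \cite{BC} allowed distributions of regularity above $-1/2$. Gy\"ongy and R\'asonyi \cite{GR} obtained the strong rate $n^{-\alpha}$, or $1/\log n$ if $\alpha=0$. Ngo and Taguchi \cite{NT} combined their argument with a removal of the drift, and reached the rate $n^{-(\alpha\wedge\beta/2)}$ for integrable drifts made of a $\beta$-H\"older part and a discontinuous part. That paper is our starting point.

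For $d\ge2$ the Yamada--Watanabe argument requires a diagonal matrix, and for full matrices no H\"older exponent below one gives uniqueness \cite{WY}. The general results on strong solutions and strong rates therefore ask for at least one derivative of $\Sigma$, in the classical or the Sobolev sense (see \cite{Ve,Kr,DGL,LL}).

Smooth noise also has limits as a regularizer of the drift. First, Hess-Childs and Rowan \cite{HR} recently showed that for additive noise in the plane, pathwise uniqueness fails for some $b\in L^\infty_tC^{-\beta}_x$, however small $\beta>0$ is. Uniqueness in law holds for $\beta<1/2$ \cite{FIR}. Second, as observed by Flandoli, Gubinelli and Priola \cite{FGP}, additive noise has no effect on the random H\"older drift $v(x-W_t)$. This is a basic obstacle for nonlinear problems, and the uniqueness theorem of Zhao \cite{Zh} for random H\"older drifts assumes Malliavin differentiability. Third, for noise of rank less than $d$, results such as \cite{CdR} need a H\"ormander-type structure and exponents above $2/3$ in the degenerate directions.

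In this paper we show that these restrictions disappear when the functions $g_i$ are \emph{rough}, that is, when their modulus of continuity is attained on every interval, up to a constant. Rough functions are open and dense in $C^{1/2+\alpha}$ for $0<\alpha<1/2$. For such $G$ we prove strong well-posedness of \eqref{SDE} and the rate $n^{-\alpha}$, for all $d$ and $m$, and for random $b$ and $\sigma$ which are H\"older continuous of orders above $2\alpha$ and $\frac12+\alpha$. Neither exponent can be lowered. One choice of $G$, corresponding to $\alpha=0$, works for all orders above $0$ and $\frac12$ at once. We also treat distributional drifts, discontinuous drifts, and mean-field equations with common noise only.

The mechanism can be seen in the scalar equation $dz=z^\beta dt+z^{1/2+\alpha}dB$, whose solution cannot leave $0$ if $\beta>2\alpha$ (see \cite{CE}). A \emph{lower} bound on the increments of $G$ pushes two solutions together in the same way. Coalescence caused by rough noise is known for Harris flows and for the strongly compressible Kraichnan model \cite{Ha,GV,LJR}. Coercivity of rough incompressible Kraichnan noise has been used to prove uniqueness for fluid equations \cite{CM,BG}. These models are translation invariant and are driven by infinitely many Brownian motions. Prokaj \cite{Pr} showed that an extra noise restores uniqueness for Tanaka's equation.

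Our setting raises three difficulties. The increment $g_i(x)-g_i(y)$ may vanish for many pairs $(x,y)$, and we replace a pointwise bound by an occupation estimate. The matrix $\sigma$ creates local time in each coordinate of the difference of two solutions, and we control it by smoothing $|z_i|$ at a scale that depends on the whole vector $z$. Finally, Zvonkin's transformation destroys the diagonal structure, so we use a different transformation at each distance between the two solutions.

Section 2 contains the notation, the assumptions and the statements. The proofs are in Section 3.

\section{Main results}

\subsection{Notations}

We write $|\cdot|$ for the Euclidean norm of vectors and matrices, and $\bar z:=|z|\wedge1$. The $i$-th coordinate or row of a process $Z$ is $Z^i$. The set of stopping times $\tau\le T$ is $\mathcal T$. For $s\notin\mathbb Z$, $C^s=B^s_{\infty,\infty}$ is the H\"older--Besov space. The symbol $\|\cdot\|_s$ denotes its norm and also that of $L^\infty C^s:=L^\infty([0,T];C^s)$.

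Fix $\alpha\in[0,\frac12)$ and put $\gamma:=\frac12+\alpha$. For $0<r\le1$ let
\[
\omega(r):=\begin{cases}\exp\big(1-\sqrt{1+\log(1/r)}\big)&\text{if }\alpha=0,\\ r^{2\alpha}&\text{if }\alpha\in(0,\frac12).\end{cases}
\]
Let $\omega(0)=0$, $\omega(r)=1$ for $r\ge1$, and $\rho(r):=\sqrt{r\omega(r)}$. We denote by $\mathcal R_\alpha$ the class of bounded scalar or vector-valued functions $g$ on $\R$ such that, for some $K\ge1$,
\begin{equation}\label{rough}
K^{-1}\rho(|I|)\le\osc_Ig:=\sup_{x,y\in I}|g(x)-g(y)|\le K\rho(|I|)
\end{equation}
for every interval $I$ of length $|I|\le1$. Thus $\mathcal R_\alpha\subset C^\gamma$. The next proposition supplies many examples.

\begin{Prop}\label{examples}
(i) The function $h_\alpha(x):=\sum_{k\ge0}\rho(2^{-k})(2+\cos(2^kx))$ belongs to $\mathcal R_\alpha$, and $h_\alpha\ge1$.
(ii) If $\alpha>0$, then $\mathcal R_\alpha$ is open and dense in $C^\gamma(\R;\R^m)$.
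\end{Prop}

\subsection{Main results}

\begin{Ass}\label{A1}
The coefficients $b$ and $\sigma$ are progressively measurable random fields, $G$ is deterministic, and the following hold for some $K\ge1$.
\begin{itemize}
\item[(i)] Each $g_i$ is bounded by $K$ and satisfies \eqref{rough}.
\item[(ii)] $|\sigma|\le K$ and $|\sigma(t,x)-\sigma(t,y)|\le K|x-y|^\theta$ with $\theta\in(\frac12+\alpha,1]$. Each row of $\Sigma(t,x)$ has length at least $1/K$.
\item[(iii)] $|b|\le K$ and $|b(t,x)-b(t,y)|\le K|x-y|^\beta$ with $\beta\in(2\alpha,1]$.
\end{itemize}
\end{Ass}

No ellipticity is required, and $m=1$ is allowed for every $d$.

\begin{Thm}\label{T1}
Let Assumption \ref{A1} hold. Then \eqref{SDE} has a unique adapted solution $X$ on the given probability space. There is a constant $C$, depending only on $K,T,d,m,\alpha,\beta,\theta$, such that the solutions $X,X'$ started from $x_0,x_0'$ satisfy
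\begin{equation}\label{lip}
\sup_{\tau\in\mathcal T}\E|X_\tau-X'_\tau|\le C\,\E|x_0-x_0'|,
\end{equation}
and such that
\begin{equation}\label{rate}
\sup_{\tau\in\mathcal T}\E|X_\tau-X^{(n)}_\tau|\le
\begin{cases}Ce^{-\sqrt{(\log n)/2}}&\text{if }\alpha=0,\\ Cn^{-\alpha}&\text{if }\alpha\in(0,\frac12).\end{cases}
\end{equation}
For $p\in(0,1)$, $\E\sup_{t\le T}|X_t-X^{(n)}_t|^p$ is at most $(1-p)^{-1}$ times the $p$-th power of the right-hand side of \eqref{rate}.
\end{Thm}

The solution is strong: as the limit of $X^{(n)}$, it is adapted to the filtration generated by $x_0$, $W$ and the coefficients. Taking $\alpha=0$ and $g_i=(0,\dots,0,\eps h_0)$ gives a universal regularization.

\begin{Cor}\label{C1}
Let $b$ and $\sigma$ be bounded, progressively measurable, and uniformly H\"older continuous in $x$, of any orders $\beta>0$ and $\theta>1/2$ respectively. Let $(W,B)$ be an $(m+1)$-dimensional Brownian motion. Then for every $\eps>0$ the system
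\[
dX^i_t=b^i(t,X_t)dt+\sigma^i(t,X_t)dW_t+\eps h_0(X^i_t)dB_t,\qquad i=1,\dots,d,
\]
has a unique strong solution. It satisfies \eqref{lip}, and \eqref{rate} with $\alpha=0$.
\end{Cor}

Uniqueness persists at the endpoint exponents if the H\"older constants are small.

\begin{Thm}\label{T2}
Let $\alpha>0$. There is $\eta=\eta(K,d,m,\alpha)>0$ such that pathwise uniqueness still holds when the two H\"older conditions in Assumption \ref{A1} are replaced by
\[
|\sigma(t,x)-\sigma(t,y)|\le\eta|x-y|^{\frac12+\alpha},\qquad|b(t,x)-b(t,y)|\le\eta|x-y|^{2\alpha}.
\]
\end{Thm}

So, among diagonal matrices of class $C^\gamma$ whose rows are bounded away from zero, an open dense set has a whole $C^\gamma$-neighbourhood of \emph{full} matrices with pathwise uniqueness. The next theorem shows that the exponents are optimal, whatever noise coefficient is used.

\begin{Thm}\label{T3}
Let $d\ge2$, let $\Sigma_0:\R^d\to\R^{d\times m}$ be bounded and continuous, and consider
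\[
dX_t=b(t,X_t)dt+\sigma(X_t)dB_t+\Sigma_0(X_t)dW_t,\qquad X_0=x_0\in\R^d,
\]
where $B$ is a finite-dimensional Brownian motion independent of $W$.
\begin{itemize}
\item[(i)] Suppose that $0<\theta\le\frac12$, or that $\Sigma_0\in C^{1/2+\alpha}$ and $0<\theta<\frac12+\alpha$. Then pathwise uniqueness fails for $b=0$ and some deterministic $\sigma\in C^\theta$ of arbitrarily small norm.
\item[(ii)] Suppose that $\Sigma_0\in C^{1/2+\alpha}$ and $0<\beta<2\alpha$. Then on some filtered probability space there is a bounded adapted drift, uniformly $\beta$-H\"older in $x$, for which the equation with $\sigma=0$ has two distinct solutions.
\end{itemize}
\end{Thm}

In particular, no bounded Lipschitz noise coefficient can replace $h_0$ in Corollary \ref{C1}, even when $\sigma=0$. We now turn to less regular drifts, under ellipticity.

\begin{Ass}\label{A2}
Assumption \ref{A1} (i) and (ii) hold, $x_0$, $b$ and $\sigma$ are deterministic, $\sigma$ does not depend on $t$, and $a:=\Sigma\Sigma^\top\ge K^{-1}I$.
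\end{Ass}

Let $b\in L^\infty C^{-\beta}$ with $0<\beta<\frac12$. For large $\lambda$ the equation
\begin{equation}\label{PDE}
\partial_tu_\lambda+\tfrac12a:\nabla^2u_\lambda+b\cdot\nabla u_\lambda-\lambda u_\lambda=-b,\qquad u_\lambda(T,\cdot)=0,
\end{equation}
has a unique solution in $L^\infty C^{2-\beta}$ (see Section \ref{S:drift}). Put $\Phi_\lambda(t,x):=x+u_\lambda(t,x)$. Following the notion of virtual solution in \cite{FIR}, we call a continuous adapted process $X$ with $X_0=x_0$ a solution of \eqref{SDE} if, for all sufficiently large $\lambda$,
\begin{equation}\label{virtual}
d\Phi_\lambda(t,X_t)=\lambda u_\lambda(t,X_t)dt+\nabla\Phi_\lambda(t,X_t)\Sigma(X_t)dW_t .
\end{equation}

\begin{Thm}\label{T4}
Let Assumption \ref{A2} hold and let $b\in L^\infty C^{-\beta}$ with $0<\beta<\frac12-\alpha$. Then \eqref{SDE} has a pathwise unique strong solution $X$, and \eqref{lip} holds. If bounded drifts $b_k$, Lipschitz in $x$, converge to $b$ in $L^\infty C^{-\beta'}$ for some $\beta'\in[\beta,\frac12-\alpha)$, then the corresponding solutions converge to $X$ uniformly in probability. If also $b\in L^1([0,T];C_b)$, then $X$ is the unique solution in the ordinary sense.
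\end{Thm}

For example, for every $\eps>0$ and every $d$ the system
\[
dX^i_t=b^i(t,X_t)dt+\big(1+\eps h_0(X^i_t)\big)dW^i_t,\qquad i=1,\dots,d,
\]
is strongly well posed for all $b\in L^\infty C^{-\beta}$ with $\beta<\frac12$. This includes the drifts of \cite[Theorem 1.3]{HR}, which lie in $L^1([0,T];C_b)$ and admit no strong solution when $\eps=0$.

\begin{Thm}\label{T5}
Let Assumption \ref{A2} hold. Let $b:\R^d\to\R^d$ be a bounded Borel function such that, for some $\beta\in(0,1]$,
\begin{equation}\label{morrey}
R^{-d}\int_{|y-x|\le R}|b(y+z)-b(y)|dy\le K(|z|/R)^\beta,\qquad x,z\in\R^d,\ 0<R\le1 .
\end{equation}
Then \eqref{SDE} has a unique strong solution in the ordinary sense, and there is a constant $C$ independent of $n$ such that
\[
\sup_{\tau\in\mathcal T}\E|X_\tau-X^{(n)}_\tau|\le
\begin{cases}Ce^{-\sqrt{(\log n)/2}}&\text{if }\alpha=0,\\ Cn^{-(\alpha\wedge\frac\beta2)}&\text{if }\alpha\in(0,\frac12).\end{cases}
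\]
\end{Thm}

Since random drifts are allowed, the method also applies to nonlinear equations. Let $\xi,\xi_1,\xi_2,\dots$ be i.i.d.\ and $\mathcal F_0$-measurable, and consider
\begin{align}
dX_t&=\int H(X_t,y)\pi_t(dy)\,dt+\Sigma(t,X_t)dW_t,\qquad X_0=\xi,\quad\pi_t=\mathrm{Law}(X_t\mid W),\label{MV}\\
dX^{j,N}_t&=\frac1N\sum_{k=1}^NH(X^{j,N}_t,X^{k,N}_t)dt+\Sigma(t,X^{j,N}_t)dW_t,\qquad X^{j,N}_0=\xi_j .\label{particles}
\end{align}
All particles are driven by the same Brownian motion, which may be scalar.

\begin{Thm}\label{T6}
Let Assumption \ref{A1} (i) and (ii) hold with $\sigma$ deterministic, and let $H:\R^{2d}\to\R^d$ be bounded and $\beta$-H\"older with $\beta\in(2\alpha,1]$. Then \eqref{MV} has a unique solution $X[\xi]$ adapted to the filtration of $(\xi,W)$, and \eqref{particles} has a unique strong solution. Moreover, with $C$ independent of $N$ and of the initial values $\xi,\xi'$,
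\[
\sup_{t\le T}\E\big|X_t[\xi]-X_t[\xi']\big|\le C\,\E|\xi-\xi'|,\qquad
\sup_{t\le T}\E\big|X^{j,N}_t-X_t[\xi_j]\big|\le\frac C{\sqrt N}.
\]
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item Condition \eqref{morrey} holds for sums of bounded $\beta$-H\"older functions, indicators of bounded Lipschitz domains and, when $d=1$, functions of the class $\mathcal A$ of \cite{NT}. Theorem \ref{T5} thus gives the rate of \cite{NT} in every dimension, for a non-diagonal matrix and without integrability of $b$.
\item Coghi and Flandoli \cite{CF} proved propagation of chaos under common noise for Lipschitz kernels. If $\Sigma$ is constant and $H(x,y)=v(x-y)$, a translation removes the noise, and the first estimate of Theorem \ref{T6} fails when $v(z)=z|z|^{\beta-1}$ near $0$ with $\beta<1$.
\item The lower bound in \eqref{rough} is essential to our proofs, so the results do not contain the one-dimensional ones for arbitrary H\"older coefficients. The constants in Corollary \ref{C1} depend on $\eps$. Theorem \ref{T3} concerns the regularity thresholds; we prove no lower bound for the Euler--Maruyama error.
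\end{enumerate}
\end{Rem}

\section{Proof of the main theorems}

The letters $c,C$ denote positive constants which depend only on the constants in the hypotheses at hand. They never depend on the parameters $\ell$, $n$ and $N$. An \emph{It\^o process} is a process with $dZ=\mu\,dt+\nu\,dW$ and $\E\int_0^T(|\mu|+|\nu|^2)dt<\infty$. We call $\mu$ its drift and $\nu$ its volatility, and we often omit the time variable.

\subsection{Some auxiliary estimates}

Let $\vartheta:=2\alpha\vee\frac12<1$. Since $0\le r\omega'(r)/\omega(r)\le\vartheta$ for $r\neq1$, the function $\omega$ is nondecreasing and subadditive, $\omega(r)/r$ and $\rho(r)/r$ are nonincreasing, and
\begin{equation}\label{scaling}
\sqrt L\,\rho(r)\le\rho(Lr)\le L^{(1+\vartheta)/2}\rho(r),\qquad L\ge1 .
\end{equation}
For $r\le1$ and $\eps>0$ we have $r\le\omega(r)$ and $c_\eps r^{2\alpha+\eps}\le\omega(r)\le r^{2\alpha}$.

For $\kappa\in(0,1]$ put $w_\kappa:=\omega^{1+\kappa/3}$. Since $1+\kappa/3<\sqrt{1+\kappa}$, we have $\omega(r^{1+\kappa})=o(w_\kappa(r))$ as $r\to0$, both for $\alpha=0$ and for $\alpha>0$. Hence, for every $\eps>0$,
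\begin{equation}\label{absorb}
c\,\bar r^{\,2\alpha+\kappa}\le\omega(r^{1+\kappa})\le\eps w_\kappa(r)+C_\eps\bar r,\qquad r\ge0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{examples}]
(i) If $|x-y|=r$, then $|h_\alpha(x)-h_\alpha(y)|\le\sum_k\rho(2^{-k})(2\wedge2^kr)\le C\rho(r)$ by \eqref{scaling}. For the lower bound, take a Schwartz function $\psi$ such that $\int e^{i\zeta y}\psi(y)dy$ equals $1$ at $\zeta=1$ and vanishes for $\zeta\notin(\frac12,2)$. Then
\[
\Big|\int\big(h_\alpha(x+2^{-k}y)-h_\alpha(x)\big)\psi(y)dy\Big|=\tfrac12\rho(2^{-k}).
\]
The region $|y|>L$ contributes at most $C\rho(2^{-k})\int_{|y|>L}|y\psi(y)|dy$, which is below $\frac14\rho(2^{-k})$ for a large fixed $L$. So the oscillation on every interval of length $2L2^{-k}$ is at least $c\rho(2^{-k})$, and \eqref{rough} follows.

(ii) Openness is clear. For density we use the Faber--Schauder expansion \cite{Ci}. The coefficient of $g$ on a dyadic interval $I=[x,y]$, $|I|\le1$, is $c_I=g(\frac{x+y}2)-\frac12(g(x)+g(y))$, so $|c_I|\le\osc_Ig$. Replace each $c_I$ with $|c_I|<\eps|I|^\gamma$ by a vector of length $\eps|I|^\gamma$. This changes $g$ by at most $C\eps$ in $C^\gamma$, and the new function is in $\mathcal R_\alpha$.
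\end{proof}

\begin{Def}
A continuous adapted process $X$ in $\R^d$ is \emph{diffusive} if for every $r\in(0,1]$ there is an It\^o process $\hat X$ such that $|\hat X-X|\le Kr^{3/2}$, the drift of $\hat X$ is bounded by $Kr^{-1/2}$, and each row of its volatility has length in $[K^{-1},K]$.
\end{Def}

Under Assumption \ref{A1}, solutions and Euler--Maruyama schemes are diffusive with $\hat X=X$, after enlarging $K$. The general definition is needed for distributional drifts.

Until the end of Section \ref{S:YW}, we assume that Assumption \ref{A1} (i) holds, that $X$ is diffusive, and that $Z$ is an $\R^d$-valued It\^o process with drift $\mu$ and volatility $\nu$. We put
\[
\Delta^i:=g_i(X^i)-g_i(X^i-Z^i).
\]
The next lemma says that $|\Delta^i|$ is of order $\rho(|Z^i|)$ for a positive proportion of the time, at every scale.

\begin{Lem}\label{occupation}
Let $w:[0,\infty)\to[0,1]$ be nondecreasing, with $w(0)=0$ and $w(2r)\le4w(r)$. There is $c_0=c_0(K)>0$ such that, with $\Gamma^i:=\{|\Delta^i|\ge c_0\rho(|Z^i|)\}$, for all $\tau\in\mathcal T$,
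\[
\E\int_0^\tau w(|Z|)dt\le C\,\E\Big[\bar Z_0+\int_0^\tau\Big(\sum_iw(|Z^i|)\1_{\Gamma^i}+\bar Z(1+|\mu|)+|\nu|^2\Big)dt\Big].
\]
The constant $C$ depends only on $K$ and $d$.
\end{Lem}

\begin{proof}
Fix $i$ and write $g=g_i$. Take an integer $L\ge4K^4$, and put $c_0=K/(4L)$, $c_1=1/(48L^2)$ and $r_0=(c_1/K)^2$. Let $s\in\R$ with $0<|s|\le r_0$.

\emph{Step 1.} Let $I$ be a closed interval of length $L|s|$. Any two points of $I$ are joined inside $I$ by at most $L$ steps of length $|s|$ and one shorter step. By \eqref{rough} and \eqref{scaling},
\[
K^{-1}\sqrt L\,\rho(|s|)\le\osc_Ig\le L\max_{x\in I}|g(x)-g(x-s)|+K\rho(|s|).
\]
So for each $j\in\mathbb Z$ there is $y_j\in[2jL|s|,(2j+1)L|s|]$ with $|g(y_j)-g(y_j-s)|\ge K\rho(|s|)/L$. If $|x-y_j|\le2c_1|s|$ and $|z-s|\le c_1|s|$, then
\begin{equation}\label{good}
|g(x)-g(x-z)|\ge K\rho(|s|)\big(L^{-1}-2\sqrt{3c_1}\big)\ge c_0\rho(|z|).
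\end{equation}

\emph{Step 2.} Consider the function equal to $(x-y_j)(y_{j+1}-x)$ on each $[y_j,y_{j+1}]$, and let $P$ be its mollification at scale $c_1|s|$. Then $P\ge0$ and $|P^{(k)}|\le C|s|^{2-k}$ for $k=0,1,2$. Moreover $P''=-2$ at distance at least $c_1|s|$ from the points $y_j$.

Fix a smooth nonzero function $\zeta:\R\to[0,1]$ supported in $[1-c_1,1+c_1]$. Let $\hat X$ correspond to $r=|s|$, so that $|\hat X-X|\le c_1|s|$. Put $A_s=\{|Z^i/s-1|\le c_1\}$. By \eqref{good}, $P''(\hat X^i)=-2$ on $A_s\setminus\Gamma^i$. By It\^o's formula, the drift of the nonnegative process $P(\hat X^i)\zeta(Z^i/s)$ is therefore at most
\[
-K^{-2}\zeta(Z^i/s)+C\1_{A_s}\big(\1_{\Gamma^i}+|s|^{1/2}+|\nu|+|\nu|^2+|s||\mu|\big).
\]
The last four terms come from $P'\zeta$, $P'\zeta'$, $P\zeta''$ and $P\zeta'$ respectively. Taking expectations,
\[
\E\int_0^\tau\zeta(Z^i/s)dt\le C\,\E\Big[s^2\1_{\{|Z^i_0/s-1|\le c_1\}}+\int_0^\tau\1_{A_s}\big(\1_{\Gamma^i}+|s|^{1/2}+|\nu|+|\nu|^2+|s||\mu|\big)dt\Big].
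\]

\emph{Step 3.} Integrate this inequality against $w(|s|)ds/|s|$ over $0<|s|\le r_0$. On $A_s$ we have $|Z^i|/2\le|s|\le2|Z^i|$. Hence
\[
\E\int_0^\tau w(|Z^i|)\1_{\{|Z^i|\le r_0/2\}}dt\le C\,\E\Big[\bar Z_0+\int_0^\tau w(|Z^i|)\big(\1_{\Gamma^i}+\bar Z^{1/2}+|\nu|+|\nu|^2+\bar Z|\mu|\big)dt\Big].
\]
On $\{|Z^i|>r_0/2\}$ we have $w(|Z^i|)\le2\bar Z/r_0$. Since $w\le1$, we also have $Cw\cdot(\bar Z^{1/2}+|\nu|)\le\frac12w+C^2(\bar Z+|\nu|^2)$, and the term $\frac12w$ can be moved to the left. We conclude by summing over $i$, because $w(|Z|)\le C\sum_iw(|Z^i|)$.
\end{proof}

\subsection{A Yamada--Watanabe approximation technique in $\R^d$}\label{S:YW}

We smooth $|z_i|$ at a scale $\delta(z)$ and then compose with a concave function. The concavity produces a negative term, which will pay for the coupling between the coordinates.

\begin{Lem}\label{ito}
Let $0\le\delta(z)\le|z|$ be such that $q:=\delta^2\in C^2(\R^d)$ and $|z||\nabla q|+|z|^2|\nabla^2q|\le Kq$. Suppose that, for some nonnegative processes $e$ and $f$,
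\[
|\mu|\le K\omega(\delta(Z))+e,\qquad|\nu^i-\Delta^i|\le K\rho(\delta(Z))+f,\quad i=1,\dots,d .
\]
For $\ell\in(0,1]$ put $D:=(q(Z)+\ell^2)^{1/2}$ and $R^i:=(|Z^i|^2+D^2)^{1/2}$. Let $\phi\in C^2(0,\infty)$ satisfy $0\le-r\phi''(r)\le\phi'(r)$. Then the drift of $\phi(R^i)$ is at most
\[
C\phi'(D)\Big(\omega(D)+e+\frac{f^2}\ell\Big)+\frac18\phi''(R^i)|\Delta^i|^2\1_{\{|Z^i|\ge D\}} .
\]
\end{Lem}

\begin{proof}
We regard $R=R^i$ as a function of $z$, and read $\delta/|z|$ as $1$ at $z=0$. For $v\in\R^d$ we have $\nabla R\cdot v=(z_iv_i+\frac12\nabla q\cdot v)/R$, so $|\nabla R|\le C$. Also
\[
\nabla^2R[v,v]=\frac{D^2v_i^2}{R^3}+\frac{\nabla^2q[v,v]}{2R}-\frac{z_iv_i\,\nabla q\cdot v}{R^3}-\frac{(\nabla q\cdot v)^2}{4R^3}
\le C\Big(\frac{D^2v_i^2}{R^3}+\frac{\delta^2|v|^2}{R|z|^2}\Big).
\]
We apply this to the columns of $\nu$, using $|\nu^i|\le C\rho(R)+f$ and $|\nu|\le C(\rho(|Z|)+f)$. Since $\omega(r)/r$ is nonincreasing,
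\[
\frac{D^2\rho(R)^2}{R^3}\le\frac DR\,\omega(R)\le\omega(D),\qquad
\frac{\delta^2\rho(|Z|)^2}{R|Z|^2}\le\frac\delta{|Z|}\,\omega(|Z|)\le\omega(\delta).
\]
As $R\ge\ell$, the drift of $R$ is at most $C(\omega(D)+e+f^2/\ell)$. The volatility $V$ of $R$ satisfies
\[
\Big|V-\frac{Z^i}R\Delta^i\Big|\le|\nu^i-\Delta^i|+C\frac\delta{|Z|}|\nu|\le C(\rho(\delta)+f),
\]
because $\rho(r)/r$ is nonincreasing. Thus $|V|^2\ge\frac14|\Delta^i|^2\1_{\{|Z^i|\ge D\}}-C(\rho(D)^2+f^2)$. The claim follows from It\^o's formula, since $\phi'(R)\le\phi'(D)$ and $0\le-\phi''(R)\le\phi'(D)/D$.
\end{proof}

The following stability estimate is the core of the paper.

\begin{Prop}\label{key}
Suppose that, for some $\kappa\in(0,1]$ and nonnegative processes $e$ and $f$,
\begin{equation}\label{hyp}
|\mu|\le K\bar Z^{2\alpha+\kappa}+e,\qquad|\nu^i-\Delta^i|\le K\bar Z^{\gamma+\kappa}+f,\quad i=1,\dots,d .
\end{equation}
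Then for all $\ell\in(0,1]$, $t\le T$ and stopping times $\tau\le t$,
\[
\E|Z_\tau|+\E\int_0^\tau w_\kappa(|Z_s|)ds\le C\Big(\E|Z_0|+\omega(\ell)+\E\int_0^t\Big(e_s+\frac{f_s^2}\ell\Big)ds\Big).
\]
\end{Prop}

\begin{proof}
We may assume that the right-hand side is finite. Choose
\[
q(z)=\frac{|z|^{2+2\kappa}}{1+|z|^{2+2\kappa}},\qquad\phi(0)=0,\qquad\phi'(r)=1+\int_r^\infty\omega(s)^{\kappa/3}\exp(-s)\frac{ds}s .
\]
Then $\bar z^{1+\kappa}/\sqrt2\le\delta(z)\le\bar z^{1+\kappa}$. By \eqref{absorb}, $\bar z^{2\alpha+\kappa}\le C\omega(\delta(z))$ and $\bar z^{\gamma+\kappa}\le C\rho(\delta(z))$. Since $\int_0^1\omega(s)^{\kappa/3}ds/s<\infty$, we have $0\le-r\phi''\le1\le\phi'\le C$. So Lemma \ref{ito} applies.

On $\Gamma^i\cap\{D\le|Z^i|\le1\}$ we have $|Z^i|\le R^i\le\sqrt2|Z^i|$, and hence
\[
-\phi''(R^i)|\Delta^i|^2\ge c\,\omega(|Z^i|)^{\kappa/3}\frac{\rho(|Z^i|)^2}{|Z^i|}=c\,w_\kappa(|Z^i|).
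\]
Outside $\{D\le|Z^i|\le1\}$ we have $w_\kappa(|Z^i|)\le\omega(D)+\bar Z$. Therefore the drift of $\sum_i\phi(R^i)$ is at most
\[
C\Big(\omega(D)+\bar Z+e+\frac{f^2}\ell\Big)-c\sum_iw_\kappa(|Z^i|)\1_{\Gamma^i}.
\]
Note that $|Z|\le\sum_i\phi(R^i)\le C(|Z|+\ell)$ and $\omega(D)\le\omega(|Z|^{1+\kappa})+\omega(\ell)$. Since $|\Delta^i|^2\le C\bar Z$, we also have $\bar Z(1+|\mu|)+|\nu|^2\le C(\bar Z+e+f^2)$. Taking expectations and using Lemma \ref{occupation}, we get
\[
\E|Z_\tau|+c\,\E\int_0^\tau w_\kappa(|Z|)ds\le C\Big(\E|Z_0|+\omega(\ell)+\E\int_0^\tau\Big(\omega(|Z|^{1+\kappa})+\bar Z+e+\frac{f^2}\ell\Big)ds\Big).
\]
By \eqref{absorb}, the term $\omega(|Z|^{1+\kappa})$ is absorbed by the left-hand side, at the cost of a larger multiple of $\bar Z$. Gronwall's inequality for deterministic $\tau$ then bounds $\E|Z_s|$ for $s\le t$. Inserting this bound gives the claim for every $\tau$.
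\end{proof}

\subsection{The method of removal of drift, scale by scale}\label{S:drift}

In this subsection Assumption \ref{A2} holds, so $a\in C^{1/2}$. The next lemma is a Schauder estimate of a standard type. We include a proof because we need negative exponents and the dependence on $\lambda$. See \cite[Chapter 2]{BCD} for the Littlewood--Paley blocks $\Pi_j$, $j\ge-1$, and for the continuity of the product $C^{1/2}\times C^s\to C^s$, $|s|<\frac12$.

\begin{Lem}\label{schauder}
Let $0<|s|<\frac12$. For all large $\lambda$ and all $F\in L^\infty C^s$, the equation $\partial_tu+\frac12a:\nabla^2u-\lambda u=-F$, $u(T,\cdot)=0$, has a unique solution in $L^\infty C^{2+s}$. It satisfies $\|u\|_{2+s}+\lambda\|u\|_s\le C\|F\|_s$, with $C$ independent of $\lambda$.
\end{Lem}

\begin{proof}
Choose $s'$ with $(s\vee0)-\frac12<s'<s\wedge0$. For $v\in C^{s'}$,
\[
\|\Pi_j(av)-a\Pi_jv\|_\infty\le C2^{-j(1/2+s')}\|v\|_{s'}\le C2^{-js}\|v\|_{s'} .
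\]
Indeed, the commutator at $x$ is $\sum_k\Pi_j((a-a(x))\Pi_kv)(x)$. A term with $k\le j+4$ is at most $C2^{-j/2}2^{-ks'}\|v\|_{s'}$. For $k>j+4$ only frequencies of $a$ of order $2^k$ contribute, and the term is at most $C2^{-k/2}2^{-ks'}\|v\|_{s'}$.

So if $u$ is a solution, then $u_j=\Pi_ju$ solves the same equation with a source $F_j$ such that $\|F_j\|_\infty\le C2^{-js}(\|F\|_s+\|u\|_{2+s'})$. Fix $x$, and rewrite this equation with the constant matrix $a(x)$ and the source $F_j+\frac12(a-a(x)):\nabla^2u_j$. Let $\tilde\Pi_j$ be an enlarged block with $\tilde\Pi_j\Pi_j=\Pi_j$. The kernel $k_t$ of $\tilde\Pi_j\exp(\frac t2a(x):\nabla^2)$ satisfies $\int|k_t(y)|(1+|2^jy|)dy\le C\exp(-c4^jt)$ for $t\le T$. Duhamel's formula evaluated at $x$ gives
\[
(\lambda+4^j)\|u_j\|_\infty\le C\big(\|F_j\|_\infty+2^{-j/2}\|\nabla^2u_j\|_\infty\big)\le C2^{-js}\big(\|F\|_s+\|u\|_{2+s'}\big).
\]
Since $\|u\|_{2+s'}\le\eps\|u\|_{2+s}+C_\eps\|u\|_s$, the estimate follows for large $\lambda$, and with it uniqueness. The estimate is uniform along the segment from $I$ to $a$. Existence therefore follows from the heat equation by the method of continuity.
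\end{proof}

Now let $b\in L^\infty C^{-\beta}$ with $0<\beta<\frac12-\alpha$. For $s=-\beta$, interpolation gives $\|u\|_{3/2}\le C\lambda^{-(1-2\beta)/4}\|F\|_{-\beta}$. Hence, for large $\lambda$, the map which sends $v$ to the solution with $F=b+b\cdot\nabla v$ is a contraction of $L^\infty C^{3/2}$. Its fixed point is the solution $u_\lambda\in L^\infty C^{2-\beta}$ of \eqref{PDE}, and it depends continuously on $b$. By interpolation,
\begin{equation}\label{ubounds}
\|u_\lambda\|_\infty\le C\lambda^{-1+\beta/2},\qquad\|\nabla u_\lambda\|_\infty\le C\lambda^{-(1-\beta)/2},\qquad\|\nabla u_\lambda\|_{1-\beta}\le C
\end{equation}
for $\lambda\ge\lambda_0$, where $C$ and $\lambda_0$ depend on $b$ only through a bound for $\|b\|_{-\beta}$. As $u_\lambda$ is Lipschitz in time with values in $C^{-\beta}$, both $u_\lambda$ and $\nabla u_\lambda$ are H\"older continuous in $(t,x)$. We take $\lambda_0$ so large that $\|\nabla u_\lambda\|_\infty\le\eps_d$ for $\lambda\ge\lambda_0$, where $\eps_d\le\frac12$ depends only on $d$ and is fixed in the next proof.

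\begin{Prop}\label{key2}
Let $X,Y$ be continuous adapted processes with deterministic initial values such that, for all $\lambda\ge\lambda_0$,
\begin{align*}
d\Phi_\lambda(t,X)&=(\lambda u_\lambda(t,X)+e_\lambda)dt+\nabla\Phi_\lambda(t,X)\Sigma(X)dW,\\
d\Phi_\lambda(t,Y)&=(\lambda u_\lambda(t,Y)+e'_\lambda)dt+\nabla\Phi_\lambda(t,Y)S\,dW.
\end{align*}
Suppose that $|e_\lambda|\le K$, $|e_\lambda|+|e'_\lambda|\le e$ and $|S-\Sigma(Y)|\le f$, where $e$ and $f$ are bounded processes. Then for $\ell=2^{-N}$, $N\ge1$,
\[
\sup_{\tau\in\mathcal T}\E|X_\tau-Y_\tau|\le C\Big(|X_0-Y_0|+\omega(\ell)+\E\int_0^T\Big(e+\frac{f^2}\ell\Big)dt\Big).
\]
\end{Prop}

\begin{proof}
\emph{Step 1.} The process $X$ is diffusive. Indeed, for $r\in(0,1]$ take $\hat X=\Phi_\lambda(t,X)$ with $\lambda=\lambda_0r^{-2}$. By \eqref{ubounds}, $|\hat X-X|\le Cr^{2-\beta}$ and the drift of $\hat X$ is bounded by $Cr^{-\beta}$. The lengths of the rows of $\nabla\Phi_\lambda\Sigma$ are bounded above and below, because $a\ge K^{-1}I$ and $\|\nabla u_\lambda\|_\infty\le\frac12$.

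\emph{Step 2.} We construct an It\^o process $Z$ close to $U:=X-Y$. Let $\chi$ be smooth, with $\chi=1$ on $\{|z|\le\frac12\}$ and $\chi=0$ on $\{|z|\ge1\}$. Put
\[
\psi_0=1-\chi,\qquad\psi_k=\chi(2^{k-1}\cdot)-\chi(2^k\cdot)\quad(0<k<N),\qquad\psi_N=\chi(2^{N-1}\cdot),
\]
and $F_k(z)=\psi_k(z)z$. Then $\sum_kF_k(z)=z$ and $|\nabla^jF_k|\le C_d2^{k(j-1)}$ for $j=1,2,3$. Define
\[
\lambda_k=\lambda_02^{k(1-2\alpha)},\qquad U_k=\Phi_{\lambda_k}(t,X)-\Phi_{\lambda_k}(t,Y),\qquad Z=\sum_{k=0}^NF_k(U_k).
\]
Let $\mu_k$ and $\nu_k$ be the drift and the volatility of $U_k$. Set
\[
\nu_*=\Sigma(X)-S,\qquad r=\bar U\vee\ell,\qquad\kappa=\min\{\tfrac12(1-2\alpha)(1-\beta),\ 1-\beta-\gamma,\ \theta-\gamma\}>0 .
\]
Note that $|\nu_*|\le Cr^\gamma+f$.

At a given time, call $k$ active if $U$ or $U_k$ lies in the support of $\psi_k$. Since $|U_k-U|\le\eps_d|U|$, the number of active $k$ is bounded by an absolute constant, and $2^{-k}$ is comparable to $r$ for each of them. For active $k$, \eqref{ubounds} gives $\|\nabla u_{\lambda_k}\|_\infty\le Cr^\kappa$, and so
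\begin{equation}\label{active}
|U_k-U|\le Cr^{1+\kappa},\qquad|\mu_k|\le Cr^{2\alpha+\kappa}+e,\qquad|\nu_k-\nu_*|\le Cr^\kappa(r^\gamma+f).
\end{equation}
For the first bound with $k=0$ we used that $u_{\lambda_0}$ is bounded. The second follows from $|\mu_k|\le\lambda_k|U_k-U|+e$, and the third from
\[
\nu_k-\nu_*=\big(\nabla u_{\lambda_k}(t,X)-\nabla u_{\lambda_k}(t,Y)\big)\Sigma(X)+\nabla u_{\lambda_k}(t,Y)\nu_* .
\]
In $Z-U=\sum_k(F_k(U_k)-F_k(U))$ only active $k$ contribute. Thus $|Z-U|\le Cr^{1+\kappa}$, and $|Z-U|\le\frac12|U|$ if $\eps_d$ is small enough.

\emph{Step 3.} By It\^o's formula, $Z$ has volatility and drift
\[
\nu=\sum_k\nabla F_k(U_k)\nu_k,\qquad\mu=\sum_k\Big(\nabla F_k(U_k)\mu_k+\frac12\nabla^2F_k(U_k):\nu_k\nu_k^\top\Big).
\]
We subtract the identities $\sum_k\nabla F_k(U)\nu_*=\nu_*$ and $\frac12\sum_k\nabla^2F_k(U):\nu_*\nu_*^\top=0$. Then \eqref{active} yields
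\begin{align*}
|\nu-\nu_*|&\le Cr^\kappa(r^\gamma+f),\\
|\mu|&\le C\big(r^{2\alpha+\kappa}+e+r^{\kappa-1}(r^\gamma+f)^2\big)\le C\big(r^{2\alpha+\kappa}+e+f^2/\ell\big).
\end{align*}
Moreover, $|\nu_*^i-\Delta^i|\le C(|Z-U|^\gamma+r^\theta)+f\le Cr^{\gamma+\kappa/2}+f$. Since $r\le2\bar Z+\ell$, condition \eqref{hyp} holds with $\kappa/2$ in place of $\kappa$, and with $e$ and $f$ replaced by
\[
C\big(e+f^2/\ell+\ell^{2\alpha+\kappa}\big)\qquad\text{and}\qquad C\big(f+\ell^{\gamma+\kappa/2}\big).
\]
As $\ell^{2\alpha+\kappa}\le C\omega(\ell)$ and $\frac12|U|\le|Z|\le\frac32|U|$, Proposition \ref{key} gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $\kappa=(\beta-2\alpha)\wedge(\theta-\gamma)$. The difference $Z=X-X'$ of two solutions satisfies \eqref{hyp} with $e=f=0$. Letting $\ell\to0$ in Proposition \ref{key} gives \eqref{lip}, and hence uniqueness.

Next let $n'\ge n$, $\ell=n^{-1/2}$, $Z=X^{(n')}-X^{(n)}$ and
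\[
V_t=|X^{(n)}_t-X^{(n)}_{\eta_n(t)}|+|X^{(n')}_t-X^{(n')}_{\eta_{n'}(t)}| .
\]
The coefficients are bounded, so $\E V_t^2\le C\ell^2$. The process $X^{(n')}$ is diffusive, and \eqref{hyp} holds with $e=CV^\beta$ and $f=C\rho(V)\le C\rho(\ell)(1+V/\ell)$. Thus $\E[e_t+f_t^2/\ell]\le C\omega(\ell)$, and Proposition \ref{key} gives
\begin{equation}\label{cauchy}
\sup_{\tau\in\mathcal T}\E|X^{(n')}_\tau-X^{(n)}_\tau|\le C\omega(n^{-1/2}).
\end{equation}
Stopping when $|Z|$ first reaches $y>0$, we obtain
\begin{equation}\label{weak}
\p\Big(\sup_{t\le T}|Z_t|\ge y\Big)\le y^{-1}\sup_{\tau\in\mathcal T}\E|Z_\tau| .
\end{equation}
So $X^{(n)}$ converges uniformly in probability. The limit solves \eqref{SDE}, because the coefficients are bounded and continuous in $x$. Fatou's lemma in \eqref{cauchy} gives \eqref{rate}. Finally, we apply \eqref{weak} to $X-X^{(n)}$, bound the probability also by $1$, and integrate against $py^{p-1}dy$. \qed

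\subsection{Proof of Theorem \ref{T2}}

Let $Z=X-X'$ be the difference of two solutions with the same initial value, and let $\eta\le1$. We apply Lemma \ref{ito} with
\[
\delta(z)=\eta|z|,\qquad\phi(r)=r^{1-\alpha},\qquad e=f=0 .
\]
Its hypotheses hold with a constant independent of $\eta$, since $|\mu|\le2K\wedge(\eta|Z|)^{2\alpha}$ and $|\nu^i-\Delta^i|\le2K\wedge(\eta|Z|)^\gamma$.

Put $w(r)=\bar r^{\,\alpha}$. Then $\phi'(D)\omega(D)\le w(D)\le\ell^\alpha+\eta^\alpha w(|Z|)+\bar Z$. On $\Gamma^i\cap\{D\le|Z^i|\le1\}$ we have $-\phi''(R^i)|\Delta^i|^2\ge cw(|Z^i|)$, and outside $\{D\le|Z^i|\le1\}$ we have $w(|Z^i|)\le w(D)+\bar Z$. Also $\bar Z\le\sum_i\phi(R^i)$. Taking expectations, using Lemma \ref{occupation} and letting $\ell\to0$, we get
\[
\E\bar Z_t+c\,\E\int_0^tw(|Z|)ds\le C\,\E\int_0^t\big(\eta^\alpha w(|Z|)+\bar Z\big)ds,
\]
where $c$ and $C$ depend only on $K,d,m,\alpha$. If $C\eta^\alpha\le c$, Gronwall's inequality gives $Z=0$. \qed

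\subsection{Proof of Theorem \ref{T3}}

For (i), we apply Assouad's embedding theorem \cite{As} to a flat torus. It gives a periodic map $\Lambda:\R^d\to\R^M$ with $c|x-y|^\theta\le|\Lambda(x)-\Lambda(y)|\le C|x-y|^\theta$ for $|x-y|\le1$. We may multiply $\Lambda$ by any small positive constant. Let $B=(B^1,\dots,B^d)$ with each $B^i$ of dimension $M$, and let the $i$-th coordinate of $\sigma(x)dB$ be $\Lambda(x)\cdot dB^i$. Put $v=0$.

For (ii), put $\sigma=0$, $v(z)=\bar z^{\,\beta}z/|z|$ and $\theta=(1+\beta)/2<\gamma$.

In both cases let $(X,Y)$ be a weak solution, started from $(x_0,x_0)$, of
\begin{align*}
dX&=\sigma(X)dB+\Sigma_0(X)dW,\\
dY&=v(Y-X)dt+\sigma(Y)dB+\Sigma_0(Y)dW+\ell^\theta dB',
\end{align*}
where $B'$ is a further independent $d$-dimensional Brownian motion. The coefficients are bounded and continuous. So such solutions exist, the laws of $(X,Y,B,W)$ are tight as $\ell\to0$, and each limit point solves the system with $\ell=0$.

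Let $Z=Y-X$, $Q(z)=|z|^2+\ell^2$ and $F=Q^{1-\theta}$. Then
\[
\nabla F=2(1-\theta)Q^{-\theta}z,\qquad\nabla^2F=2(1-\theta)Q^{-\theta}\big(I-2\theta zz^\top/Q\big).
\]
Since $d>2\theta$, the trace of $\nabla^2F$ is at least $cQ^{-\theta}$. The noises $B$ and $B'$ give $Z$ a covariance which is a multiple of the identity. Hence, for $|Z|\le1$, the drift of $F(Z)$ is at least
\[
cQ^{-\theta}\big(|Z|^{2\theta}+\ell^{2\theta}\big)+J\ge c+J,
\]
where $J$ is the contribution of $\Sigma_0$. If $\theta\le\frac12$, then $F$ is convex and $J\ge0$. Otherwise $|J|\le C|Z|^{2\gamma-2\theta}$. So the drift is at least $c/2$ while $|Z|\le r_0$, for some $r_0>0$ independent of $\ell$.

With $\tau=T\wedge\inf\{t:|Z_t|\ge r_0\}$ we get $\E F(Z_\tau)\ge\frac c2\E\tau$. If $\sup_t|Z_t|$ tended to $0$ in probability as $\ell\to0$, the left-hand side would tend to $0$ and the right-hand side to $cT/2$. Therefore $\p(X\ne Y)>0$ for some limit point. This proves (i). For (ii), both $X$ and $Y$ solve the equation with the drift $b(t,x)=v(x-X_t)$. \qed

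\subsection{Proof of Theorem \ref{T4}}

Given two solutions, we enlarge $\lambda_0$ so that both satisfy \eqref{virtual} for $\lambda\ge\lambda_0$. Proposition \ref{key2} with $e=f=0$ and $\ell\to0$ gives pathwise uniqueness.

Let $b_k$ be as in the statement. Spatial mollifications of $b$ are an example. Replacing $\beta$ by $\beta'$ does not change $u_\lambda$, so we may assume that $b_k\to b$ in $L^\infty C^{-\beta}$. Let $X^{[k]}$ be the strong solution with drift $b_k$ given by Theorem \ref{T1}, and let $u^{[k]}_\lambda$ solve \eqref{PDE} for $b_k$. We can choose $\lambda_0$ independently of $k$ and $x_0$, and then $u^{[k]}_\lambda\to u_\lambda$ in $L^\infty C^{2-\beta}$ for $\lambda\ge\lambda_0$. By Lemma \ref{schauder} with $s=\frac14$, we have $u^{[k]}_\lambda\in L^\infty C^{9/4}$ and $\partial_tu^{[k]}_\lambda\in L^\infty C^{1/4}$. So It\^o's formula applies, and $X^{[k]}$ satisfies \eqref{virtual} with $u^{[k]}_\lambda$.

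The It\^o processes $X^{[k]}+u^{[k]}_{\lambda_0}(t,X^{[k]})$ have uniformly bounded coefficients. The functions $u^{[k]}_{\lambda_0}$ are $\frac12$-Lipschitz in $x$ and equicontinuous in $t$. Hence the laws of $X^{[k]}$ are tight. Consider a limit in law of $(X^{[k]},X^{[k']},W)$ along any two subsequences. The coefficients in \eqref{virtual} are bounded and continuous and converge uniformly. So the limit consists of two solutions driven by the same Brownian motion, and they coincide.

By \cite[Lemma 1.1]{GK}, a sequence converges in probability if every pair of subsequences has a joint limit point in law supported on the diagonal. Thus $X^{[k]}$ converges uniformly in probability to a strong solution $X$. It satisfies \eqref{virtual} for all $\lambda\ge\lambda_0$, so Proposition \ref{key2} gives \eqref{lip}.

Finally let $b\in L^1([0,T];C_b)$, and let $b_k$ be its mollifications. An ordinary weak solution exists by the usual compactness argument. If $X'$ is any ordinary solution, It\^o's formula gives \eqref{virtual} for $u^{[k]}_\lambda$ with the additional drift $(I+\nabla u^{[k]}_\lambda)(b-b_k)(t,X')$. Its integral tends to $0$ by dominated convergence. So $X'$ satisfies \eqref{virtual} and equals the strong solution. \qed

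\subsection{Proof of Theorem \ref{T5}}

A weak solution exists by Girsanov's theorem. We prove the error bound for an arbitrary solution $X$. This gives pathwise uniqueness and strong existence as well, since $X$ is then the limit of $X^{(n)}$.

Let $Y=X^{(n)}$ and $\ell=2^{-N}\in(\frac14n^{-1/2},\frac12n^{-1/2}]$. Let $\tilde b$ be the mollification of $b$ at scale $\ell$, and put $\eps=(1-\gamma)/2$. Then $\|\tilde b\|_{-\eps}\le C$ and $\|\tilde b\|_\eps\le C\ell^{-\eps}$. We apply Section \ref{S:drift} to $\tilde b\in C^{-\eps}$. Lemma \ref{schauder} with $s=\eps$ and $F=\tilde b+\tilde b\cdot\nabla u_\lambda$ gives $\|u_\lambda\|_{2+\eps}\le C\ell^{-\eps}$, uniformly in $\lambda\ge\lambda_0$. By It\^o's formula, the hypotheses of Proposition \ref{key2} hold with $S=\Sigma(Y_{\eta_n(t)})$ and
\begin{align*}
e_\lambda&=\nabla\Phi_\lambda(t,X_t)(b-\tilde b)(X_t),\\
e'_\lambda&=\nabla\Phi_\lambda(t,Y_t)\big(b(Y_{\eta_n(t)})-\tilde b(Y_t)\big)+\tfrac12\big(a(Y_{\eta_n(t)})-a(Y_t)\big):\nabla^2u_\lambda(t,Y_t).
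\end{align*}
With $V_t=|Y_t-Y_{\eta_n(t)}|$ we may take
\[
f=C\rho(\bar V),\qquad e=C\big(|(b-\tilde b)(X_t)|+|b(Y_{\eta_n(t)})-\tilde b(Y_t)|+\ell^{-\eps}f\big).
\]
As before, $\E f^2/\ell\le C\omega(\ell)$. Also $\ell^{-\eps}\E f\le C\ell^{\gamma-\eps}\le C\omega(\ell)$, because $\gamma-\eps>2\alpha$.

For the remaining terms put $M(y)=\ell^{-d}\int|b(y+z)-b(y)|\exp(-|z|/\ell)dz$. For all $y$ and $v$ we have $|b(y)-\tilde b(y+v)|\le C\exp(|v|/\ell)M(y)$. Since $\E[\exp(V_t/\ell)\mid\mathcal F_{\eta_n(t)}]\le C$, it follows that
\[
\E e_t\le C\big(\E M(X_t)+\E M(Y_{\eta_n(t)})+\omega(\ell)\big).
\]
The drift is bounded and measurable, and $a$ is uniformly elliptic and H\"older continuous. Under these conditions the density of $X_t$ is at most $Ct^{-d/2}\exp(-c|y-x_0|^2/t)$ \cite{MPZ}. The same bound holds for $Y_t$ at positive grid times, uniformly in $n$ \cite[Theorem 2.1]{LM}. By \eqref{morrey}, the mean of $M$ over any ball of radius $R\le1$ is at most $C(\ell/R)^\beta$. Covering $\R^d$ by balls of radius $\sqrt t\wedge1$, we find
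\[
\E M(X_t)+\E M(Y_{\eta_n(t)})\le C\ell^\beta t^{-\beta/2},\qquad t\ge T/n .
\]
Since $M$ is bounded, the interval $[0,T/n]$ contributes at most $C/n$. Hence $\E\int_0^Te\,dt\le C(\ell^\beta+\omega(\ell))$, and Proposition \ref{key2} completes the proof. \qed

\subsection{Proof of Theorem \ref{T6}}

Let $\kappa=(\beta-2\alpha)\wedge(\theta-\gamma)$ and $A_Z(t):=\E\int_0^t\bar Z_s^\beta ds$. When \eqref{hyp} holds with $f=0$, Proposition \ref{key} and \eqref{absorb} give, for every $\eps>0$,
\begin{gather}
\E|Z_t|+\E\int_0^tw_\kappa(|Z|)ds\le C\Big(\E|Z_0|+\E\int_0^te\,ds\Big),\label{mf1}\\
A_Z(t)\le\eps\,\E\int_0^tw_\kappa(|Z|)ds+C_\eps\int_0^t\E|Z_s|ds .\label{mf2}
\end{gather}

Let $Y$ be progressively measurable for the filtration of $(\xi,W)$. Since $\xi$ is independent of $W$, the drift $b(t,x)=\E[H(x,Y_t)\mid W]$ is obtained by integrating out $\xi$, and it satisfies Assumption \ref{A1} (iii). Let $\Psi Y$ be the solution of \eqref{SDE} with this drift and initial value $\xi$. For $Z=\Psi Y-\Psi Y'$, condition \eqref{hyp} holds with $f=0$ and $e=C\,\E[(|Y-Y'|\wedge1)^\beta\mid W]$. For small $\eps$, \eqref{mf1} and \eqref{mf2} give
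\[
A_Z(t)\le\tfrac14A_{Y-Y'}(t)+C\int_0^tA_{Y-Y'}(s)ds .
\]
So, for large $L$, the map $\Psi$ is a contraction for the complete metric $\sup_{t\le T}\exp(-Lt)A_{Y-Y'}(t)$. Its fixed point is the unique solution of \eqref{MV}. The system \eqref{particles} is an instance of \eqref{SDE} in dimension $Nd$, so Theorem \ref{T1} applies to it.

For $Z=X[\xi]-X[\xi']$ we have $\E\int_0^te\,ds\le CA_Z(t)$. Next consider the $d$-dimensional process $Z=X^{j,N}-X[\xi_j]$. Given $W$, the processes $X[\xi_k]$ are i.i.d.\ with marginals $\pi_t$, so
\[
\E\Big|\frac1N\sum_{k=1}^NH(X_t[\xi_j],X_t[\xi_k])-\int H(X_t[\xi_j],y)\pi_t(dy)\Big|\le\frac C{\sqrt N}.
\]
By exchangeability, \eqref{hyp} holds with $f=0$ and $\E\int_0^te\,ds\le C(A_Z(t)+N^{-1/2})$. In both cases we insert \eqref{mf2} into \eqref{mf1}, absorb the term containing $w_\kappa$, and apply Gronwall's inequality. \qed

\begin{thebibliography}{99}\small

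\bibitem{As} P. Assouad, Plongements lipschitziens dans $\R^n$, Bull. Soc. Math. France 111 (1983).

\bibitem{BG} M. Bagnara and L. Galeati, Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise, arXiv:2601.05982.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BC} R. F. Bass and Z.-Q. Chen, Stochastic differential equations for Dirichlet processes, Probab. Theory Related Fields 121 (2001).

\bibitem{CdR} P.-E. Chaudru de Raynal, Strong existence and uniqueness for degenerate SDE with H\"older drift, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).

\bibitem{CE} A. S. Cherny and H.-J. Engelbert, \emph{Singular Stochastic Differential Equations}, Lecture Notes in Math. 1858, Springer, 2005.

\bibitem{Ci} Z. Ciesielski, On the isomorphisms of the spaces $H_\alpha$ and $m$, Bull. Acad. Polon. Sci. 8 (1960).

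\bibitem{CF} M. Coghi and F. Flandoli, Propagation of chaos for interacting particles subject to environmental noise, Ann. Appl. Probab. 26 (2016).

\bibitem{CM} M. Coghi and M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity, arXiv:2308.03216.

\bibitem{DGL} K. Dareiotis, M. Gerencs\'er and K. L\^e, Quantifying a convergence theorem of Gy\"ongy and Krylov, Ann. Appl. Probab. 33 (2023).

\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola, Well-posedness of the transport equation by stochastic perturbation, Invent. Math. 180 (2010).

\bibitem{FIR} F. Flandoli, E. Issoglio and F. Russo, Multidimensional stochastic differential equations with distributional drift, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{GV} K. Gaw\c{e}dzki and M. Vergassola, Phase transition in the passive scalar advection, Physica D 138 (2000).

\bibitem{GK} I. Gy\"ongy and N. Krylov, Existence of strong solutions for It\^o's stochastic equations via approximations, Probab. Theory Related Fields 105 (1996).

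\bibitem{GR} I. Gy\"ongy and M. R\'asonyi, A note on Euler approximations for SDEs with H\"older continuous diffusion coefficients, Stochastic Process. Appl. 121 (2011).

\bibitem{Ha} T. E. Harris, Coalescing and noncoalescing stochastic flows in $R_1$, Stochastic Process. Appl. 17 (1984).

\bibitem{HR} E. Hess-Childs and K. Rowan, Sharp pathwise nonuniqueness for additive SDEs, arXiv:2604.23883.

\bibitem{Kr} N. V. Krylov, On strong solutions of It\^o's equations with $\sigma\in W^1_d$ and $b\in L_d$, Ann. Probab. 49 (2021).

\bibitem{LL} K. L\^e and C. Ling, Taming singular stochastic differential equations: a numerical method, arXiv:2110.01343.

\bibitem{LJR} Y. Le Jan and O. Raimond, Integration of Brownian vector fields, Ann. Probab. 30 (2002).

\bibitem{LM} V. Lemaire and S. Menozzi, On some non asymptotic bounds for the Euler scheme, Electron. J. Probab. 15 (2010).

\bibitem{MPZ} S. Menozzi, A. Pesce and X. Zhang, Density and gradient estimates for non degenerate Brownian SDEs with unbounded measurable drift, J. Differential Equations 272 (2021).

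\bibitem{NT} H.-L. Ngo and D. Taguchi, On the Euler--Maruyama approximation for one-dimensional stochastic differential equations with irregular coefficients, IMA J. Numer. Anal. 37 (2017); arXiv:1509.06532.

\bibitem{Pr} V. Prokaj, The solution of the perturbed Tanaka-equation is pathwise unique, Ann. Probab. 41 (2013).

\bibitem{Ve} A. Yu. Veretennikov, On strong solutions and explicit formulas for solutions of stochastic integral equations, Math. USSR Sb. 39 (1981).

\bibitem{WY} S. Watanabe and T. Yamada, On the uniqueness of solutions of stochastic differential equations II, J. Math. Kyoto Univ. 11 (1971).

\bibitem{YW} T. Yamada and S. Watanabe, On the uniqueness of solutions of stochastic differential equations, J. Math. Kyoto Univ. 11 (1971).

\bibitem{Zh} G. Zhao, SDEs with random and irregular coefficients, arXiv:2003.04436.

\bibitem{Zv} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, Math. USSR Sb. 22 (1974).

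\end{thebibliography}

\end{document}
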